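\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\SHF}{SHF}

\title{Homogenisation of the critical two-dimensional\\ stochastic heat flow}
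\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation
\[
\partial_t u-\nabla\cdot a\nabla u=\sigma u\,\xi_\delta
\]
on $\R^2$, where $a$ is uniformly elliptic and $\xi_\delta$ is space-time white noise mollified in space at scale $\delta$. For constant $a$ and critically tuned $\sigma$, its limit as $\delta\to0$ is the critical stochastic heat flow. We construct this limit for all symmetric, time-independent, measurable $a$ and for all H\"older continuous space-time dependent $a$. We then show that it homogenises: in a periodic or ergodic medium oscillating at scale $\eps$, every joint limit $\eps,\delta\to0$ gives the flow of the homogenised matrix. The inverse coupling $\sigma^{-2}$ is tuned to the Wick counterterm of the additive equation. It has an explicit two-scale form in periodic media, and is a deterministic constant in random media with finite range of dependence when $\delta=\eps$.
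\end{abstract}

\tableofcontents

\section{Introduction}

For a constant, symmetric, positive definite matrix $\bar A$, the stochastic heat equation
\[
\partial_t u-\nabla\cdot\bar A\nabla u=\sigma u\,\xi\qquad\text{on }\R\times\R^2,
\]
driven by space-time white noise, is scaling critical. It therefore lies outside the reach of regularity structures and paracontrolled calculus. Bertini and Cancrini \cite{BC98} found that, with $\xi$ replaced by a spatial mollification $\xi_\delta$, the second moment has a non-trivial limit when
\[
\sigma^{-2}=\frac{|\log\delta|}{4\pi\sqrt{\det\bar A}}+\text{const}.
\]
Higher moments were obtained in \cite{CSZ19,GQT21}. The limiting process, the \emph{critical stochastic heat flow}, was constructed by Caravenna, Sun and Zygouras \cite{CSZ23} from directed polymers. Tsai \cite{Tsa24} characterised it axiomatically and proved that the mollified equation converges to it. See \cite{DHP26,Sur26} for further models with the same limit.

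This article concerns the same equation in a heterogeneous medium,
\begin{equation}\label{eq:she}
\partial_t u-\nabla\cdot a(t,x)\nabla u=\sigma(t,x)\,u\,\xi_\delta .
\end{equation}
We ask whether a critical flow exists when $a$ is not constant, and whether it homogenises when $a$ oscillates rapidly. To our knowledge both questions were open even for smooth periodic $a$. We answer both positively. For instance, let $a=A(t/\eps^2,x/\eps)$ with $A$ periodic and H\"older continuous, and let $\bar A$ be the homogenised matrix. Put $D=\det(A^s)^{-1/2}$ and $\bar D=\det(\bar A^s)^{-1/2}$, where the superscript denotes the symmetric part. Theorem~\ref{thm:periodic} provides bounded constants $c_{\eps,\delta}$ such that, for $\vartheta\in\R$ and
\begin{equation}\label{eq:coupling}
\sigma^{-2}(t,x)=\frac{\log_+(\eps/\delta)}{4\pi}\,D(t/\eps^2,x/\eps)+\frac{|\log(\eps\vee\delta)|}{4\pi}\,\bar D+c_{\eps,\delta}-\vartheta,
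\end{equation}
the solutions converge to a critical flow with matrix $\bar A$, however $(\eps,\delta)$ tends to $0$. Theorem~\ref{thm:random} is the corresponding quenched result for random media. Both follow from Theorem~\ref{thm:main}, which requires no regularity or stationarity of the coefficients.

Our starting point is the work of Hairer and Singh \cite{HS23} on the $\phi^4_2$ equation, from which we take two ideas. The first is to let homogenisation enter only through estimates on heat kernels. The second is to split the Wick counterterm into a logarithm governed by the frozen coefficient, a logarithm governed by the homogenised one, and a bounded oscillating remainder of which only the mean survives. The first three terms of \eqref{eq:coupling} have exactly this form. They now appear as an inverse coupling rather than as a mass, for the following reason. The second moment of \eqref{eq:she} is governed by $(\sigma^{-2}-K)^{-1}$, where $K$ is essentially the square of the heat kernel, and $K1$ is the Wick counterterm. If $\sigma^{-2}-K1$ is of order one, then $\sigma^{-2}-K$ is a jump operator of logarithmic order plus an oscillating potential. The jump operator gives just enough compactness to average the potential.

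Other homogenisation results for singular SPDEs are \cite{CX23,CFX24,CX24,HS25}. They treat subcritical equations in periodic media, and random media are singled out in \cite{CFX24} as a considerably harder problem. These works write the solution as a continuous function of finitely many stochastic objects and obtain convergence in probability. No such description is available for \eqref{eq:she}, and our convergence is in law.

Several tools come from the constant coefficient theory. The reduction of the moments to a system on the collision sets goes back to \cite{DFT94,DR04,GQT21}, and weighted Schur tests in $L^p$ were used for it in \cite{CSZ23}. Lindeberg's method was applied to the flow in \cite{CSZ23}, and our version, which exchanges time slabs, follows \cite{Tsa24}. What is new is the analysis of $\sigma^{-2}-K$, for which the Fourier and renewal formulae of those works are unavailable.

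\paragraph{Outline of the article.} The argument has two steps.
\begin{enumerate}
\item Show that the moment operators of \eqref{eq:she} are bounded on $L^p$ and converge strongly on $L^2$, to limits determined by the limiting heat kernel and $\vartheta$.
\item Deduce convergence in law, by showing that short time slabs contribute little and can be exchanged one at a time.
\end{enumerate}
The rest of this section recalls the heat kernel estimates we rely on and states the results. Section~\ref{sec:kernels} derives estimates on the collision kernels. Sections~\ref{sec:apriori} and~\ref{sec:continuity} carry out the first step. Section~\ref{sec:stoch} contains the stochastic estimates for the second, which is completed in Section~\ref{sec:proofs}. A lemma on step functions is deferred to Appendix~\ref{app:step}, and Appendix~\ref{app:index} lists the kernels.

\subsection{Notation and function spaces}

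We write $B_r(x)$ for open balls and $G_u$ for the centred Gaussian density with covariance $u\,\mathrm{Id}$, in the dimension of its argument. Lebesgue norms are denoted by $\|\cdot\|_p$, and $p'$ is the exponent conjugate to $p$. For a Radon measure $Z$ on $\R^2\times\R^2$ we put $\la g,Zf\ra=\int g(x)f(y)\,Z(dx,dy)$, and we identify non-negative kernels with measures and with integral operators.

Let $\fM$ be the space of continuous maps from $\{(s,t):s\le t\}$ to the positive Radon measures on $\R^2\times\R^2$ with the vague topology. With locally uniform convergence it is a Polish space.

We fix an ellipticity constant $\Lambda$ and a probability density $\rho\in C_c^\infty(B_1)$ on $\R^2$. We set $R=\rho*\rho(-\,\cdot)$, $\rho_\delta=\delta^{-2}\rho(\cdot/\delta)$ and $R_\delta=\delta^{-2}R(\cdot/\delta)$. Constants $c,C$, and those implicit in $\lesssim$, may change from line to line. They never depend on $\eps$, $\delta$ or the index $n$ of a sequence.

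\subsection{Heat kernels for rough coefficients}

A \emph{coefficient} is a measurable map $a:\R\times\R^2\to\R^{2\times2}$ with $e\cdot ae\ge|e|^2/\Lambda$ and $|ae|\le\Lambda|e|$ for all $e\in\R^2$. Let $\Gamma=\Gamma_a(t,x;s,y)$ be the fundamental solution of $\partial_t-\nabla\cdot a\nabla$, and $\Gamma_{s,t}$ the operator with this kernel. The following is due to Nash and Aronson \cite{Nas58,Aro68}.

\begin{prop}\label{prop:aronson}
The kernel $\Gamma$ satisfies the Chapman--Kolmogorov identity and has integral one in each of $x$ and $y$. There are $C,\gamma>0$ depending only on $\Lambda$ such that
\begin{equation}\label{eq:aronson}
G_{(t-s)/C}(x-y)\lesssim\Gamma(t,x;s,y)\lesssim G_{C(t-s)}(x-y).
\end{equation}
If $|t-t'|+|s-s'|+|x-x'|^2+|y-y'|^2\le\eta\le(t-s)/2$, then
\begin{equation}\label{eq:nash}
|\Gamma(t,x;s,y)-\Gamma(t',x';s',y')|\lesssim\Big(\frac{\eta}{t-s}\Big)^{\gamma}G_{C(t-s)}(x-y).
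\end{equation}
\end{prop}

For H\"older coefficients one may freeze $a$ at either endpoint, see \cite[Sec.~1.2]{HS23}.

\begin{prop}\label{prop:frozen}
Let $a$ be $\theta$-H\"older continuous for the parabolic distance, with $\theta\in(0,1)$. For $0<t-s\le1$ and either of the constant matrices $b\in\{a(t,x),a(s,y)\}$,
\[
|\Gamma_a-\Gamma_b|(t,x;s,y)\lesssim(t-s)^{\theta/2}\,G_{C(t-s)}(x-y).
\]
The constants depend only on $\Lambda$, $\theta$ and the H\"older seminorm of $a$.
\end{prop}

\subsection{Periodic and stochastic homogenisation}

We write $a_n\to a$ if $\Gamma_{a_n}\to\Gamma_a$ pointwise on $\{t>s\}$. By \eqref{eq:nash} the convergence is then locally uniform. Given a coefficient $A$, put $A_\eps(t,x)=A(t/\eps^2,x/\eps)$. We enlarge $\Lambda$ if necessary so that homogenised matrices are coefficients. The next result is from \cite{GS20}.

\begin{prop}\label{prop:GS}
If $A$ is $\Z^3$-periodic, with homogenised matrix $\bar A$, then
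\[
|\Gamma_{A_\eps}-\Gamma_{\bar A}|(t,x;s,y)\lesssim\frac{\eps}{\sqrt{t-s}}\,G_{C(t-s)}(x-y).
\]
\end{prop}

A \emph{random medium} is a symmetric, time-independent random coefficient $A$ which is stationary and ergodic under the shifts of $\Z^2$.

\begin{prop}\label{prop:AKM}
For a random medium there is a constant deterministic matrix $\bar A$ such that $A_\eps\to\bar A$ almost surely. If $A$ has finite range of dependence, there are $\nu>0$ and random variables $\mathcal X(x)\ge1$, with $\sup_x\E\mathcal X(x)^q<\infty$ for all $q$, such that
\[
\Big|\Gamma_A(t,x;0,x)-\frac{\bar D}{4\pi t}\Big|\lesssim t^{-1-\nu}\qquad\text{for }t\ge\mathcal X(x)^2 .
\]
\end{prop}

The first statement combines the classical convergence of semigroups \cite{JKO94} with \eqref{eq:nash}. The second is the on-diagonal case of the homogenisation estimate for the parabolic Green function in \cite[Ch.~8]{AKM19}.

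\subsection{Main results}

A \emph{model} is a triple $(a,\delta,\sigma)$ consisting of a coefficient, a scale $\delta\in(0,1]$ and a bounded, positive Borel function $\sigma$ on $\R\times\R^2$. Let $\xi_\delta=\rho_\delta*\xi$, the convolution being in space. As in \cite{BC98}, the fundamental solution of the It\^o equation \eqref{eq:she}, in mild form, is given by the Feynman--Kac formula
\begin{equation}\label{eq:FK}
Z(t,x;s,y)=\Gamma(t,x;s,y)\,\mathbf E\exp\Big(\int_s^t\sigma(r,X_r)\,\xi_\delta(dr,X_r)-\frac{R_\delta(0)}2\int_s^t\sigma(r,X_r)^2dr\Big).
\end{equation}
Here $X$ is the bridge from $(s,y)$ to $(t,x)$ of the diffusion with transition density $\Gamma$. The operators $Z_{s,t}$ with these kernels are positive, independent over disjoint time intervals, and satisfy $Z_{r,t}Z_{s,r}=Z_{s,t}$.

Define the collision densities
\begin{align*}
\kappa(u;t,x,y)&=\iint\Gamma(t,x;t-u,x')\,\Gamma(t,y;t-u,y')\,R_\delta(x'-y')\,dx'dy',\\
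\kappa^*(u;t,x,y)&=\iint\Gamma(t+u,x';t,x)\,\Gamma(t+u,y';t,y)\,R_\delta(x'-y')\,dx'dy',
\end{align*}
and set
\begin{equation}\label{eq:v}
\cC(t,x,y)=\int_0^1\kappa(u;t,x,y)\,du,\qquad v(t,x)=v_{a,\delta}(t,x)=\int\cC(t,x,y)R_\delta(x-y)\,dy .
\end{equation}
We define $\cC^*$ and $v^*$ in the same way from $\kappa^*$. The function $\cC$ is the covariance of the solution to the additive equation run for unit time, so $v$ is its Wick counterterm. The distance of $\sigma^{-2}$ from the counterterm is measured by
\[
\Xi(x)=1+\sup_{t\in\R,\ y\in B_{2\delta}(x)}\big(|\sigma^{-2}-v|+|\sigma^{-2}-v^*|\big)(t,y).
\]

\begin{definition}
A sequence of models $(a_n,\delta_n,\sigma_n)$ is \emph{admissible} if $\delta_n\to0$ and
\begin{equation}\label{eq:adm}
\limsup_{n\to\infty}\ \sup_{x\in\R^2}\int_{B_1(x)}e^{q\,\Xi_n}<\infty\qquad\text{for every }q>0 .
\end{equation}
\end{definition}

Condition \eqref{eq:adm} holds in particular if the $\Xi_n$ are uniformly bounded. The extra room is needed only for random media.

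\begin{theorem}\label{thm:main}
Let $(a_n,\delta_n,\sigma_n)$ be admissible. Assume that $a_n\to a$, and that $v_n-\sigma_n^{-2}$ converges in the sense of distributions to some $\vartheta\in L^\infty(\R\times\R^2)$. Then the fundamental solutions $Z^n$ converge in law in $\fM$. The limit law, denoted by $\SHF(a,\vartheta)$, depends only on $\Gamma_a$ and $\vartheta$, and not on the sequence or on $\rho$. Furthermore, the following hold for the limit $Z$ and $f,g\in C_c(\R^2)$.
\begin{enumerate}
\item All joint moments of the variables $\la g,Z^n_{s,t}f\ra$ converge, and $\E Z_{s,t}=\Gamma_{s,t}$. If $s<t$ and $f,g$ are non-negative and non-zero, then $\la g,Z_{s,t}f\ra$ has positive variance.
\item The measures $Z_{s,t}$ are independent over disjoint time intervals.
\item Let $J_m$ be operators with kernels in $C_c(\R^4)$ that converge strongly to the identity on $L^2(\R^2)$. For $s<r<t$ one has $\la g,Z_{r,t}J_mZ_{s,r}f\ra\to\la g,Z_{s,t}f\ra$ in $L^2(\Omega)$.
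\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:CSZ}
For $a=\frac12\mathrm{Id}$ one computes, with $\gamma_E$ Euler's constant,
\[
4\pi v=2|\log\delta|+\log4-\gamma_E-2\iint\log|w-w'|\,R(w)R(w')\,dw\,dw'+o(1).
\]
For constant $\sigma_n$, our hypothesis is thus the usual critical window. By \cite{Tsa24}, $\SHF(\frac12\mathrm{Id},\vartheta)$ for constant $\vartheta$ is the flow of \cite{CSZ23}, with parameter $4\pi\vartheta$ in their convention. For constant $\bar A$, the flow $\SHF(\bar A,\vartheta)$ is obtained from the one with parameter $8\pi\vartheta/\bar D$ by a linear change of variables. These identifications are not used in the proofs.
\end{remark}

Call a family $\mathfrak A$ of coefficients \emph{balanced} if $\sup_{a\in\mathfrak A}\sup_{\delta\le1}\|v_{a,\delta}-v^*_{a,\delta}\|_\infty<\infty$.

\begin{corollary}\label{cor:existence}
Let $\mathfrak A$ be balanced. For $a\in\mathfrak A$ and bounded $\vartheta$, the solutions with $\sigma^{-2}=v_{a,\delta}-\vartheta$ converge in law to $\SHF(a,\vartheta)$ as $\delta\to0$. If $a_n\to a$ in $\mathfrak A$ and $\vartheta_n\to\vartheta$ weakly-$*$ in $L^\infty$, then $\SHF(a_n,\vartheta_n)\to\SHF(a,\vartheta)$. Each of the following families is balanced:
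\begin{enumerate}
\item all symmetric, time-independent coefficients;
\item all coefficients obeying a common parabolic H\"older bound;
\item $\{A_\eps:\eps\in(0,1]\}\cup\{\bar A\}$, for $A$ periodic and H\"older continuous.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not know whether every measurable, time-dependent coefficient is balanced.
\end{remark}

\subsubsection{Periodic media}

\begin{theorem}\label{thm:periodic}
Let $A$ be a $\Z^3$-periodic, H\"older continuous coefficient. There is a bounded family of constants $(c_{\eps,\delta})_{\eps,\delta\in(0,1]}$ with the following property. For every $\vartheta\in\R$, the fundamental solution of \eqref{eq:she} with $a=A_\eps$ and $\sigma$ given by \eqref{eq:coupling} converges in law in $\fM$ to $\SHF(\bar A,\vartheta)$ as $(\eps,\delta)\to0$.
\end{theorem}

\begin{remark}
The constant $c_{\eps,\delta}$ is the cell average of the difference between $v_{A_\eps,\delta}$ and the two logarithmic terms in \eqref{eq:coupling}. Changing it by an amount of order one changes the parameter of the limit. For $\delta\ge\eps$ the coupling \eqref{eq:coupling} is constant.
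\end{remark}

\subsubsection{Random media}

\begin{theorem}\label{thm:random}
Let $A$ be a random medium independent of $\xi$, let $a=A_\eps$ and $\vartheta\in\R$. The following hold for almost every realisation of $A$.
\begin{enumerate}
\item With $\sigma^{-2}=v_{A_\eps,\delta}-\vartheta$, the fundamental solution converges in law in $\fM$ to $\SHF(\bar A,\vartheta)$ as $(\eps,\delta)\to0$.
\item Suppose that $A$ has finite range of dependence. There is a deterministic constant $c_A$, given in \eqref{eq:cA}, such that for
\[
\delta=\eps,\qquad\sigma^{-2}=\frac{\bar D}{4\pi}|\log\eps|+c_A-\vartheta,
\]
the finite-dimensional distributions converge to those of $\SHF(\bar A,\vartheta)$ as $\eps\to0$.
\end{enumerate}
\end{theorem}

\section{Estimates for Collision Kernels}\label{sec:kernels}

In Sections~\ref{sec:kernels}--\ref{sec:stoch} we fix an admissible sequence and usually drop the index $n$. Estimates that use \eqref{eq:adm} are asserted for all sufficiently large $n$.

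We shall repeatedly use \emph{time reversal}, which replaces $a(t,x)$ by $a(-t,x)^{\mathsf T}$ and $\sigma(t,x)$ by $\sigma(-t,x)$. Up to reflecting time, it exchanges $v$ with $v^*$ and, by \eqref{eq:FK}, $Z_{s,t}$ with its adjoint. It preserves admissibility.

\subsection{The counterterm}

\begin{lemma}\label{lem:kappa}
For every coefficient and all $\delta\in(0,1]$, $u>0$, one has $\kappa(u;t,x,y)\lesssim G_{C(u+\delta^2)}(x-y)$. If $x,y\in B_{4\delta}(x_0)$ and $u\ge\delta^2$, then
\begin{equation}\label{eq:kappa}
\kappa(u;t,x,y)\gtrsim\frac1u,\qquad\Big|\kappa(u;t,x,y)-\int\Gamma(t,x_0;t-u,z)^2dz\Big|\lesssim\frac1u\Big(\frac{\delta^2}u\Big)^\gamma .
\end{equation}
In particular, for $|x-y|<2\delta$, each of $\cC(t,x,y)$, $v(t,x)$ and $v(t,y)$ equals
\begin{equation}\label{eq:vapprox}
\int_{\delta^2}^1\int\Gamma(t,x;t-u,z)^2\,dz\,du+O(1).
\end{equation}
The time-reversed statements hold for $\kappa^*$, $\cC^*$ and $v^*$.
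\end{lemma}

\begin{proof}
The upper bound follows from \eqref{eq:aronson} and $R_\delta\lesssim G_{\delta^2}$. For the lower bound, restrict the integral defining $\kappa$ to $|x'-x_0|\le\sqrt u$, where both heat kernels are at least $c/u$.

The second estimate in \eqref{eq:kappa} follows from the upper bounds if $u\le40\delta^2$. For larger $u$, use \eqref{eq:nash} with $\eta=20\delta^2$ to replace both heat kernels by $\Gamma(t,x_0;t-u,x')$. Integrating in $u$ gives \eqref{eq:vapprox}, since the range $u\le\delta^2$ contributes $O(1)$.
\end{proof}

Two particles interact with strength $\beta(t,x,y)=\sigma(t,x)\sigma(t,y)$. The next lemma transfers our hypotheses from $\sigma$ to $\beta$.

\begin{lemma}\label{lem:beta}
For $|x-y|<2\delta$,
\begin{equation}\label{eq:beta}
|\beta^{-1}-\cC|(t,x,y)+|\beta^{-1}-\cC^*|(t,x,y)\lesssim\Xi(x).
\end{equation}
If $v_n^*-\sigma_n^{-2}\to\vartheta$ in the sense of distributions, then
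\[
\int(\cC_n^*-\beta_n^{-1})(t,x,x+\delta_nw)\,R(w)\,dw\ \longrightarrow\ \vartheta(t,x)\qquad\text{weakly in }L^2_{\rm loc}.
\]
\end{lemma}

\begin{proof}
The number $\beta^{-1}(t,x,y)$ lies between $\sigma^{-2}(t,x)$ and $\sigma^{-2}(t,y)$, so \eqref{eq:beta} follows from Lemma~\ref{lem:kappa}. The sequence in the second claim is therefore bounded in $L^2_{\rm loc}$, and it suffices to identify its distributional limit.

Every non-empty set $\{\Xi>\lambda\}$ contains a ball of radius $2\delta$. Hence \eqref{eq:adm} gives $\sup\Xi=o(|\log\delta|)$, and so $\sigma^{-2}\asymp|\log\delta|$. For $|x-y|<2\delta$ it follows that
\[
\beta^{-1}(t,x,y)-\tfrac12\big(\sigma^{-2}(t,x)+\sigma^{-2}(t,y)\big)=-\tfrac12\big(\sigma^{-1}(t,x)-\sigma^{-1}(t,y)\big)^2=O\Big(\frac{\Xi(x)^2}{|\log\delta|}\Big).
\]
Up to an error vanishing in $L^1_{\rm loc}$, our sequence thus equals $v^*-\sigma^{-2}+\frac12(\sigma^{-2}-R_\delta*\sigma^{-2})$. Against a test function, the last term is $O(\delta|\log\delta|)$.
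\end{proof}

\subsection{Operators between collision sets}

Fix $k\ge2$ and $p\in(1,\infty)$. From now on $x=(x_1,\dots,x_k)\in\R^{2k}$ and $\zeta=(t,x)$. For a pair $\alpha=\{i<j\}$ put
\[
x_\alpha=x_i-x_j,\qquad\beta_\alpha(\zeta)=\beta(t,x_i,x_j),\qquad m_\alpha(d\zeta)=R_\delta(x_\alpha)\,dx\,dt .
\]
Let $K(\zeta,\zeta')=\one_{t>t'}\prod_{l\le k}\Gamma(t,x_l;t',x'_l)$. We call $u=t-t'$ the \emph{lag}. For a set $S\subset(0,\infty)$ we write $K^S$ for $K$ restricted to lags in $S$. Define
\begin{gather*}
K_{\alpha\alpha'}\psi(\zeta)=\int K(\zeta,\zeta')\psi(\zeta')\,m_{\alpha'}(d\zeta'),\qquad\cI_sF(\zeta)=\int K(\zeta,(s,x'))F(x')\,dx',\\
\cO_{t,\alpha}\psi(x)=\int K((t,x),\zeta')\psi(\zeta')\,m_\alpha(d\zeta').
\end{gather*}
The first two are viewed as functions on the space with measure $m_\alpha$. Norms and pairings of such functions refer to this measure.

\begin{lemma}\label{lem:schur}
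The operators $\cI_s:L^p(\R^{2k})\to L^p(m_\alpha)$, $\cO_{t,\alpha}:L^p(m_\alpha)\to L^p(\R^{2k})$ and, for $\alpha\ne\alpha'$, $K_{\alpha\alpha'}:L^p(m_{\alpha'})\to L^p(m_\alpha)$ have norm at most $C(k,p,\Lambda,\rho)$.
\end{lemma}

\begin{proof}
Let $d_\alpha(x)=\delta+|x_\alpha|$. We use two elementary bounds, valid for $z\in\R^2$:
\begin{align}
\int G_{Cu}(z')\,(\delta+|z'-z|)^{-b}\,dz'&\lesssim(u+\delta^2)^{-b/2}&&\text{for }0<b<2,\label{eq:E1}\\
\int_0^\infty(u+\delta^2)^{-b/2}\,G_{C(u+\delta^2)}(z)\,du&\lesssim(\delta+|z|)^{-b}&&\text{for }b>0.\label{eq:E2}
\end{align}
Let $\alpha\neq\alpha'$ and $0<b<2$. Then
\[
\int K(\zeta,\zeta')\,d_\alpha(x')^{-b}\,m_{\alpha'}(d\zeta')\lesssim d_{\alpha'}(x)^{-b}.
\]
To see this, pick $l\in\alpha\setminus\alpha'$ and integrate first over $x_l'$ using \eqref{eq:E1}. Then integrate over the other space variables using Lemma~\ref{lem:kappa}, and over the lag using \eqref{eq:E2}. Symmetrically, $\int K(\zeta,\zeta')d_{\alpha'}(x)^{-b}m_\alpha(d\zeta)\lesssim d_\alpha(x')^{-b}$. Schur's test with the weights $d_{\alpha'}^{-1/(pp')}$ and $d_\alpha^{-1/(pp')}$ now bounds $K_{\alpha\alpha'}$.

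By H\"older's inequality and \eqref{eq:E1},
\[
|\cI_sF|^p\le\cI_s\big(|F|^pd_\alpha^{p-1}\big)\,\big(\cI_sd_\alpha^{-1}\big)^{p-1}\lesssim(t-s+\delta^2)^{-(p-1)/2}\,\cI_s\big(|F|^pd_\alpha^{p-1}\big).
\]
Integrating against $m_\alpha$ and using \eqref{eq:E2} with $b=p-1$ bounds $\cI_s$. The adjoint of $\cO_{t,\alpha}$ is an operator of the same type for the reversed coefficient, so it is bounded on $L^{p'}$.
\end{proof}

\subsection{Coercivity}

The diagonal operator $K_{\alpha\alpha}$ diverges logarithmically as $\delta\to0$, and has to be combined with the coupling. We set
\[
\cL_\alpha=\beta_\alpha^{-1}-K_{\alpha\alpha}.
\]
Since the particles outside $\alpha$ integrate to one,
\begin{equation}\label{eq:mass}
K^S_{\alpha\alpha}1(\zeta)=\int_S\kappa(u;t,x_i,x_j)\,du,\qquad(K^S_{\alpha\alpha})^*1(\zeta)=\int_S\kappa^*(u;t,x_i,x_j)\,du .
\end{equation}
It is convenient to use coordinates $(t,y,w)$, where $y\in\R^{2k-2}$ is obtained from $x$ by deleting $x_j$, and $x_j=x_i+\delta w$. In these coordinates $m_\alpha=dt\,dy\,R(w)dw$ does not depend on $\delta$. Bounding the heat kernel of particle $j$ by its supremum gives
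\begin{equation}\label{eq:Kbound}
K(\zeta,\zeta')\lesssim u^{-1}G_{Cu}(y-y').
\end{equation}
Define the energies and averaging operators
\[
\cE^S(\phi)=\iint K^S(\zeta,\zeta')\big(\phi(\zeta)-\phi(\zeta')\big)^2m_\alpha(d\zeta)m_\alpha(d\zeta'),\qquad M_\eta\phi=\frac{K_{\alpha\alpha}^{[\eta,\sqrt\eta]}\phi}{K_{\alpha\alpha}^{[\eta,\sqrt\eta]}1}.
\]
For $\delta^2\le\eta<1$ the denominator is comparable to $|\log\eta|$, by \eqref{eq:mass} and Lemma~\ref{lem:kappa}. Jensen's inequality therefore yields
\begin{equation}\label{eq:poincare}
\|\phi-M_\eta\phi\|_2^2\lesssim\frac{\cE^{[\eta,\sqrt\eta]}(\phi)}{|\log\eta|}.
\end{equation}

\begin{prop}\label{prop:coercive}
There is $c>0$ such that the following holds for every sufficiently small $T_0$ and all $n\ge n_0(T_0)$. If $\psi\in L^p(m_\alpha)$ is non-negative and supported in a time interval of length $T_0$, then
\[
\la\psi^{p-1},\cL_\alpha\psi\ra\ge c\,|\log T_0|\,\|\psi\|_p^p+c\,\cE^{(0,T_0]}(\psi^{p/2}).
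\]
For $p=2$ this holds without the sign condition.
\end{prop}

\begin{proof}
Write $\cE=\cE^{(0,T_0]}$ and $\phi=\psi^{p/2}$. We use Young's inequality with remainder,
\[
X^{p-1}Y\le\frac{X^p}{p'}+\frac{Y^p}p-\frac{(X^{p/2}-Y^{p/2})^2}{p\vee p'}\qquad(X,Y\ge0).
\]
It follows by expanding the square and applying the weighted arithmetic--geometric mean inequality, and for $p=2$ it is an identity for all real $X,Y$. Only lags up to $T_0$ contribute to $\la\psi^{p-1},K_{\alpha\alpha}\psi\ra$. For $\delta^2\le T_0$, \eqref{eq:mass} and \eqref{eq:kappa} give $K^{(0,T_0]}_{\alpha\alpha}1\le\cC-c|\log T_0|$, and likewise for the adjoint with $\cC^*$. Together with \eqref{eq:beta} we obtain
\begin{equation}\label{eq:precoercive}
\la\psi^{p-1},\cL_\alpha\psi\ra\ge c|\log T_0|\,\|\phi\|_2^2+c\,\cE(\phi)-C\int\Xi(x_i)\,\phi^2\,dm_\alpha .
\end{equation}
It remains to absorb the last term.

Given $q$, let $b_q\ge3$ bound the integrals in \eqref{eq:adm} for large $n$, and take $T_0\le1/b_q$. For $l\ge1$ put
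\[
\eta_l=T_0^{2^l},\qquad\lambda_l=|\log\eta_l|,\qquad E_l=\{\Xi>4\lambda_l/q\}.
\]
By Markov's inequality, $E_l$ meets every unit ball in a set of measure at most $b_q\eta_l^4\le\eta_l^3$. If $E_l$ is non-empty it contains a ball of radius $2\delta$, so $\delta^2\le\eta_l$ and \eqref{eq:poincare} applies with $\eta=\eta_l$. By Jensen's inequality and \eqref{eq:Kbound},
\[
\|\one_{E_l}(x_i)M_{\eta_l}\phi\|_2^2\lesssim\sup_{\eta_l\le u\le1}\|G_{Cu}*\one_{E_l}\|_\infty\,\|\phi\|_2^2\lesssim\eta_l^2\|\phi\|_2^2 .
\]
Consequently
\[
\lambda_l\|\one_{E_l}(x_i)\phi\|_2^2\lesssim\cE^{[\eta_l,\sqrt{\eta_l}]}(\phi)+\lambda_l\eta_l^2\|\phi\|_2^2 .
\]
The intervals $[\eta_l,\sqrt{\eta_l}]$ lie in $(0,T_0]$ and have disjoint interiors. Since $q\,\Xi\le4\lambda_1+8\sum_l\lambda_l\one_{E_l}$, summing over $l$ gives
\[
\int\Xi(x_i)\,\phi^2\,dm_\alpha\le\frac Cq\Big(|\log T_0|\,\|\phi\|_2^2+\cE(\phi)\Big),
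\]
with $C$ independent of $q$ and $T_0$. Choosing $q$ large and inserting this in \eqref{eq:precoercive} completes the proof.
\end{proof}

\section{An A Priori Bound on the Moments}\label{sec:apriori}

Let $Q^k_{s,t}=\E Z_{s,t}^{\otimes k}$. These operators are positive, satisfy $Q^k_{r,t}Q^k_{s,r}=Q^k_{s,t}$, and $Q^1_{s,t}=\Gamma_{s,t}$. By \eqref{eq:FK}, $Q^k$ is the Feynman--Kac propagator of $k$ independent diffusions in the bounded potential $\sum_\alpha\beta_\alpha R_\delta(x_\alpha)$.

Given $F\in L^p(\R^{2k})$ and an interval $I=(s,s')$, define the \emph{charges}
\[
\psi_\alpha(t,x)=\one_I(t)\,\beta_\alpha(t,x)\,Q^k_{s,t}F(x).
\]
Duhamel's formula reads
\begin{equation}\label{eq:duhamel}
Q^k_{s,t}F=\Gamma_{s,t}^{\otimes k}F+\sum_\alpha\cO_{t,\alpha}\psi_\alpha\qquad(s\le t\le s').
\end{equation}
Evaluating it on the support of $m_\alpha$ gives a closed system,
\begin{equation}\label{eq:system}
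\cL_\alpha\psi_\alpha=\cI_sF+\sum_{\alpha'\ne\alpha}K_{\alpha\alpha'}\psi_{\alpha'}\qquad\text{for }t\in I .
\end{equation}

\begin{prop}\label{prop:moments}
For $k\ge2$, $p\in(1,\infty)$, $T>0$ and all large $n$,
\[
\|Q^k_{s,s'}F\|_p+\sum_\alpha\|\psi_\alpha\|_{L^p(m_\alpha)}\lesssim\|F\|_p
\]
uniformly over $0\le s'-s\le T$.
\end{prop}

\begin{proof}
By positivity we may take $F\ge0$. Suppose first that $s'-s\le T_0$. The charges belong to $L^p(m_\alpha)$, because the potential is bounded for each $n$. Pair \eqref{eq:system} with $\psi_\alpha^{p-1}$. Proposition~\ref{prop:coercive} and Lemma~\ref{lem:schur} give
\begin{equation}\label{eq:absorb}
c|\log T_0|\,\|\psi_\alpha\|_p\le C\|F\|_p+C\sum_{\alpha'\ne\alpha}\|\psi_{\alpha'}\|_p .
\end{equation}
Fix $T_0$ with $c|\log T_0|\ge Ck^2$ and sum over $\alpha$ to bound the charges. The bound on $Q^k_{s,s'}F$ follows from \eqref{eq:duhamel} and Lemma~\ref{lem:schur}. A longer interval is divided into pieces of length at most $T_0$.
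\end{proof}

\section{Continuity of the Moment Operators}\label{sec:continuity}

\begin{prop}\label{prop:weak}
Assume that $a_n\to a$ and that $v_n^*-\sigma_n^{-2}\to\vartheta\in L^\infty$ in the sense of distributions. For every $k\ge2$ and $s<s'$ there is a bounded operator $S$ on $L^2(\R^{2k})$, determined by $\Gamma=\Gamma_a$ and $\vartheta$, such that
\[
F_n\rightharpoonup F\text{ in }L^2\qquad\Longrightarrow\qquad Q^{k,n}_{s,s'}F_n\rightharpoonup SF\text{ in }L^2 .
\]
If $k=2$ and $F\ge0$ is non-zero, then $SF>\Gamma^{\otimes2}_{s,s'}F$ almost everywhere.
\end{prop}

\begin{proof}
Both claims are stable under composition. We may thus assume that $I=(s,s')$ has length at most $T_0$, with $T_0$ as in the preceding proof for $p=2$.

In the coordinates $(t,y,w)$, the charges $\psi^n_\alpha$ of $F_n$ form a bounded sequence in a fixed Hilbert space. Pass to a subsequence along which $\psi_\alpha^n\rightharpoonup\psi_\alpha$ for all $\alpha$. In these coordinates the kernels of $K^n_{\alpha\alpha'}$, $\cI^n_s$ and $\cO^n_{t,\alpha}$ converge pointwise. Their limits are obtained by using $\Gamma_a$ and setting $\delta=0$, and do not depend on $w$. We denote them by the same symbols without $n$, and write $z=(t,y)$. By Fatou's lemma they obey the bounds of Lemma~\ref{lem:schur}.

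\emph{Step 1: the charges converge strongly in $L^2_{\rm loc}$.} Pairing \eqref{eq:system} with $\psi^n_\alpha$ and using Proposition~\ref{prop:coercive} shows that $\cE^{(0,T_0]}(\psi_\alpha^n)\lesssim1$. For fixed $\eta\le T_0^2$, \eqref{eq:poincare} then gives
\[
\limsup_{n\to\infty}\|\psi_\alpha^n-M_\eta^n\psi_\alpha^n\|_2^2\lesssim|\log\eta|^{-1}.
\]
For fixed $\zeta$, the function $K_n^{[\eta,\sqrt\eta]}(\zeta,\cdot)$ converges in $L^1\cap L^2$, by \eqref{eq:Kbound} and dominated convergence. Hence $M^n_\eta\psi^n_\alpha$ converges pointwise and boundedly to a function of $z$ alone. Letting $\eta\to0$, we find that $\psi_\alpha^n\to\psi_\alpha$ in $L^2_{\rm loc}$ and that $\psi_\alpha$ does not depend on $w$. (For a fixed, translation invariant kernel, this compactness mechanism appears in \cite{JW20}.)

\emph{Step 2: the limiting system.} For $m\ge2$ and $\eta=4^{-m}|I|$, partition $I\times\R^{2k-2}$ into a grid of boxes of duration $\eta$ and side $\sqrt\eta$, nested in $m$. Let $\Pi_m$ be the orthogonal projection onto the functions that are constant on each box. Take $\chi$ in the range of $\Pi_m$ with bounded support, extended by zero to $t\notin I$. By \eqref{eq:mass}, for $t'\in I$,
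\[
(\cL^n_\alpha)^*\chi=(\beta_n^{-1}-\cC_n^*)\chi+\cA^n_\alpha\chi,\qquad\cA_\alpha^n\chi(\zeta')=\int K_n^{(0,1]}(\zeta,\zeta')\big(\chi(z')-\chi(z)\big)\,m_\alpha(d\zeta).
\]
We pair \eqref{eq:system} with $\chi$ and pass to the limit term by term.

By \eqref{eq:beta}, the functions $(\beta_n^{-1}-\cC_n^*)\chi$ are bounded in $L^2$, and they have a fixed bounded support. Step 1 and Lemma~\ref{lem:beta} therefore give
\[
\la\psi_\alpha^n,(\beta_n^{-1}-\cC_n^*)\chi\ra\to-\la\psi_\alpha,\vartheta\chi\ra,\qquad\text{where }\vartheta=\vartheta(t,x_i).
\]
Next, \eqref{eq:Kbound} shows that the integral defining $\cA^n_\alpha\chi$ is dominated by a multiple of
\begin{equation}\label{eq:omega}
\omega_\chi(z')=\int_0^1\int u^{-1}G_{Cu}(y-y')\,|\chi(z')-\chi(t'+u,y)|\,dy\,du .
\end{equation}
This function lies in $L^2(I\times\R^{2k-2})$ by Lemma~\ref{lem:step}. So $\cA_\alpha^n\chi\to\cA_\alpha\chi$ strongly, where $\cA_\alpha$ is defined with the limiting kernel.

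The functions $\cI^n_sF_n$ are bounded in $L^2$ and converge pointwise to $\cI_sF$. Hence they converge weakly.

Finally, let $\alpha'\ne\alpha$. We claim that $(K^n_{\alpha\alpha'})^*\chi\to K_{\alpha\alpha'}^*\chi$ strongly in $L^2$ on $\{t'\in I\}$. The contribution of lags larger than a fixed $h>0$ converges by dominated convergence. By Lemma~\ref{lem:kappa}, the contribution of smaller lags has $L^1$ norm at most
\[
C\int|\chi|\int_0^hG_{C(u+\delta^2)}(x_{\alpha'})\,du\,dm_\alpha\lesssim h ,
\]
as one sees by integrating first over a particle in $\alpha'\setminus\alpha$. Its $L^4$ norm is bounded by Lemma~\ref{lem:schur}, so its $L^2$ norm is $O(h^{1/3})$. The same holds for the limit by Fatou's lemma, and the claim follows.

Altogether,
\begin{equation}\label{eq:limit}
\la\psi_\alpha,(\cA_\alpha-\vartheta)\chi\ra=\la\cI_sF,\chi\ra+\sum_{\alpha'\ne\alpha}\la K_{\alpha\alpha'}\psi_{\alpha'},\chi\ra .
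\end{equation}
Applying Proposition~\ref{prop:coercive} to $\chi$ and passing to the limit in the same way gives
\begin{equation}\label{eq:limitcoercive}
\la\chi,(\cA_\alpha-\vartheta)\chi\ra\ge c|\log T_0|\,\|\chi\|_2^2 .
\end{equation}
By Lemma~\ref{lem:step}, $\cA_\alpha$ is bounded on the range of $\Pi_m$. So \eqref{eq:limit} and \eqref{eq:limitcoercive} hold for all $\chi$ in this range.

\emph{Step 3: uniqueness.} Let $(\phi_\alpha)$ be the difference of two $L^2$ solutions of \eqref{eq:limit}, and take $\chi=\Pi_m\phi_\alpha$. Then
\begin{align*}
c|\log T_0|\,\|\chi\|_2^2&\le\la\phi_\alpha,(\cA_\alpha-\vartheta)\chi\ra-\la(1-\Pi_m)\phi_\alpha,(1-\Pi_m)(\cA_\alpha-\vartheta)\chi\ra\\
&\le C\|\phi_\alpha\|_2\sum_{\alpha'\ne\alpha}\|\phi_{\alpha'}\|_2+C'\|(1-\Pi_m)\phi_\alpha\|_2\,\|\phi_\alpha\|_2 .
\end{align*}
Here $c$ and $C$ are as in \eqref{eq:absorb}, and $C'$ is independent of $m$ by Lemma~\ref{lem:step}. The last term vanishes as $m\to\infty$. What remains is \eqref{eq:absorb} with $F=0$, so $\phi_\alpha=0$ for all $\alpha$.

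\emph{Step 4: conclusion.} The system \eqref{eq:limit} involves only $\Gamma_a$, $\vartheta$ and $F$, and by Step 3 the whole sequence of charges converges to its solution. Let $H\in C_c(\R^{2k})$. By dominated convergence, $((\Gamma^n_{s,s'})^{\otimes k})^*H$ and $\one_I(\cO^n_{s',\alpha})^*H$ converge strongly in $L^2$. Pairing \eqref{eq:duhamel} with $H$ proves the first claim, with
\[
SF=\Gamma_{s,s'}^{\otimes k}F+\sum_\alpha\cO_{s',\alpha}\psi_\alpha .
\]
If $k=2$ and $F_n=F\ge0$ is non-zero, the single charge $\psi_\alpha$ is non-negative. It is non-zero by \eqref{eq:limit}, since $\cI_sF>0$. As the heat kernel is strictly positive, $\cO_{s',\alpha}\psi_\alpha>0$.
\end{proof}

\begin{corollary}\label{cor:strong}
Under the assumptions of Theorem~\ref{thm:main}, for every $k\ge1$ and $s\le t$, the operators $Q^{k,n}_{s,t}$ converge strongly on $L^2(\R^{2k})$. The limit $\bar Q^k_{s,t}$ is determined by $\Gamma_a$ and $\vartheta$.
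\end{corollary}

\begin{proof}
For $k=1$ this follows from dominated convergence. For $k\ge2$ and $s<t$ write $Q_n=Q^{k,n}_{s,t}$. The time-reversed sequence satisfies the hypotheses of Proposition~\ref{prop:weak}. So there is an operator $S$ such that $Q_n^*H_n\rightharpoonup SH$ whenever $H_n\rightharpoonup H$. Constant sequences $H_n$ show that $Q_nF\rightharpoonup S^*F$. Taking $H_n=Q_nF$ then gives
\[
\|Q_nF\|_2^2=\la Q_n^*Q_nF,F\ra\to\la SS^*F,F\ra=\|S^*F\|_2^2 ,
\]
so the convergence is strong.
\end{proof}

\section{Stochastic Estimates}\label{sec:stoch}

We now bound the contribution of the noise in a short time slab. In this section $p=15$, and $x,y$ are points of $\R^2$.

\begin{prop}\label{prop:slab}
Let $k\ge1$ and $0<\tau=t'-t\le1$. Let $\mathsf f,\mathsf g$ be non-negative random functions on $\R^2$ such that $\mathsf f$, $\mathsf g$ and the noise on $(t,t')$ are independent. Assume that for some constant $C_0$,
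\[
\|\E\,\mathsf f^{\otimes2k}\|_p+\|\E\,\mathsf g^{\otimes4k}\|_p\le C_0,\qquad\E\,\mathsf g(x)\le C_0\,e^{-|x|^2/C_0}.
\]
Then, for all large $n$,
\[
\|\la\mathsf g,(Z_{t,t'}-\Gamma_{t,t'})\mathsf f\ra\|_{L^{2k}(\Omega)}\lesssim\tau^{2/5},
\]
where the implicit constant depends on $\mathsf f$ and $\mathsf g$ only through $C_0$.
\end{prop}

\begin{proof}
Put $u_r=Z_{t,r}\mathsf f$ and $\ell_r=\Gamma_{r,t'}^*\mathsf g$. By the mild form of \eqref{eq:she}, the variable to be estimated is
\[
X=\int_t^{t'}\!\!\int\ell_r(x)\,\sigma(r,x)\,u_r(x)\,\xi_\delta(dr,x)\,dx .
\]
On $(t,t')\times\R^4$ let $m=R_\delta(x-y)\,dr\,dx\,dy$ and $\mu=\beta(r,x,y)u_r(x)u_r(y)\,m$. Apply the Burkholder--Davis--Gundy inequality conditionally on $\mathsf g$, and then Minkowski's inequality conditionally on $\mu$, which is independent of $\mathsf g$. This gives
\begin{equation}\label{eq:BDG}
\|X\|^2_{L^{2k}(\Omega)}\lesssim\Big\|\int H\,d\mu\Big\|_{L^k(\Omega)},\qquad H(r,x,y)=\|\ell_r(x)\|_{L^{2k}(\Omega)}\|\ell_r(y)\|_{L^{2k}(\Omega)} .
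\end{equation}

We first bound $H$. By H\"older's inequality and \eqref{eq:aronson},
\[
\E\,\ell_r(x)^{4k}\le\|\Gamma(t',\cdot\,;r,x)\|_{p'}^{4k}\,\|\E\,\mathsf g^{\otimes4k}\|_p\lesssim(t'-r)^{-4k/p},
\]
while $\E\,\ell_r(x)\lesssim e^{-c|x|^2}$. Interpolation gives $\|\ell_r(x)\|_{L^{2k}(\Omega)}\lesssim(t'-r)^{-1/p}e^{-|x|}$. Hence
\[
\|H\|_{L^{p'}(m)}\lesssim\tau^{1-3/p}=\tau^{4/5}.
\]
By \eqref{eq:BDG}, it remains to show that $\E(\int H\,d\mu)^k\lesssim\|H\|^k_{L^{p'}(m)}$.

For $r\in[t,t']$ define positive linear functionals $N_j(r,\cdot)$ on functions on $\R^{4j}$. Let $N_0(r,F)=F$, and
\begin{gather*}
N_j(r,F)=\int_r^{t'}N_{j-1}(r_1,F_{r_1})\,dr_1,\\
F_{r_1}=\iint(H\beta)(r_1,x,y)\,(Q^{2j}_{r,r_1}F)(x,y,\cdot)\,R_\delta(x-y)\,dx\,dy .
\end{gather*}
Expand $(\int H\,d\mu)^k$ and order the $k$ times. By independence over disjoint intervals, the expectation is computed by evolving $2k$ particles up to the first time, integrating out one pair, evolving the others up to the second time, and so on. That is,
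\[
\E\Big(\int H\,d\mu\Big)^k=k!\,N_k(t,\E\,\mathsf f^{\otimes2k}).
\]
The function $\beta\,Q^{2j}_{r,\cdot}F$ is a charge. H\"older's inequality and Proposition~\ref{prop:moments} therefore give
\[
\int_r^{t'}\|F_{r_1}\|_p\,dr_1\le\|H\|_{L^{p'}(m)}\,\|\psi_{\{1,2\}}\|_p\lesssim\|H\|_{L^{p'}(m)}\|F\|_p .
\]
By induction $N_j(r,F)\lesssim\|H\|_{L^{p'}(m)}^j\|F\|_p$, as required.
\end{proof}

\begin{remark}\label{rem:slab}
Let $f,g\in C_c(\R^2)$ be non-negative, and let $s\le t<t'\le t''$ lie in a bounded set. Then $\mathsf f=Z_{s,t}f$ and $\mathsf g=Z_{t',t''}^*g$ satisfy the hypotheses with a uniform $C_0$. This follows from \eqref{eq:aronson} and from Proposition~\ref{prop:moments} with exponents $p$ and $p'$. It remains true if $\mathsf f$ or $\mathsf g$ is built from another admissible sequence with an independent noise.
\end{remark}

\begin{corollary}\label{cor:tight}
For an admissible sequence, the laws of $Z^n$ are tight in $\fM$.
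\end{corollary}

\begin{proof}
Let $f,g$ be non-negative, Lipschitz and compactly supported. For $s\le t<t'\le t+1$ in a bounded set,
\[
\la g,(Z_{s,t'}-Z_{s,t})f\ra=\la g,(Z_{t,t'}-\Gamma_{t,t'})Z_{s,t}f\ra+\la\Gamma^*_{t,t'}g-g,Z_{s,t}f\ra .
\]
In $L^8(\Omega)$, the first term is $O(|t'-t|^{2/5})$ by Proposition~\ref{prop:slab}. Since $Q^8$ is bounded on $L^2$, the second is at most $C\|\Gamma_{t,t'}^*g-g\|_2\lesssim|t'-t|^{1/2}$. Increments in $s$ are bounded by time reversal. For each of the finitely many $n$ not covered, the same bounds hold with constants depending on $n$, since the potential is bounded.

By Kolmogorov's criterion, $(s,t)\mapsto\la g,Z^n_{s,t}f\ra$ is tight among continuous functions. The products $g\otimes f$ dominate the indicators of compact sets, and countably many of them determine the vague topology. The claim follows from the Arzel\`a--Ascoli theorem.
\end{proof}

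\section{Proof of the Main Results}\label{sec:proofs}

We first prove the general theorem. The other results then reduce to estimates on the counterterm.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider two sequences satisfying the hypotheses with the same $\Gamma_a$ and $\vartheta$, possibly with different mollifiers. Let $Z^n$ and $\tilde Z^n$ be their solutions, driven by independent noises. Fix times $s_l<s_l'$ and non-negative $f_l,g_l\in C_c(\R^2)$ for $l=1,\dots,d$, and a function $\Phi\in C_b^3(\R^d)$. Write $\mathbf X(Z)=(\la g_l,Z_{s_l,s_l'}f_l\ra)_{l\le d}$. We shall show that
\begin{equation}\label{eq:goal}
\E\,\Phi(\mathbf X(Z^n))-\E\,\Phi(\mathbf X(\tilde Z^n))\to0 .
\end{equation}
This applies in particular to two subsequences of one sequence. Together with Corollary~\ref{cor:tight}, it thus proves both the convergence and the universality of the limit.

Choose a partition $t_0<\dots<t_N$ containing all the $s_l,s_l'$, with mesh at most $\tau\le1$ and $N\lesssim1/\tau$. The vector $\mathbf X$ is built from products of the operators attached to the $N$ slabs. Let $\mathbf X^j$ be the vector obtained by using $Z^n$ on the first $j$ slabs and $\tilde Z^n$ on the others. Then $\mathbf X^N=\mathbf X(Z^n)$ and $\mathbf X^0=\mathbf X(\tilde Z^n)$.

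Fix $j$, write $(t,t')=(t_{j-1},t_j)$, and drop the index $n$. Let $\mathcal G$ be generated by both noises outside $(t,t')$. Decompose
\[
\mathbf X^j=Y+W,\qquad\mathbf X^{j-1}=\tilde Y+\tilde W,
\]
where $Y,\tilde Y$ are the conditional expectations given $\mathcal G$. Let $V,\tilde V$ be the conditional covariance matrices of $W,\tilde W$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
|\E\Phi(\mathbf X^j)-\E\Phi(\mathbf X^{j-1})|\lesssim\E\big[|Y-\tilde Y|(1+|V|)\big]+\E|V-\tilde V|+\E|W|^3+\E|\tilde W|^3 .
\end{equation}
If $(t,t')\not\subset(s_l,s_l')$, then $Y_l=\tilde Y_l$ and $W_l=\tilde W_l=0$. For the other indices put $\mathsf f_l=Z_{s_l,t}f_l$ and $\mathsf g_l=\tilde Z_{t',s_l'}^*g_l$. Then
\begin{gather*}
Y_l=\la\mathsf g_l,\Gamma_{t,t'}\mathsf f_l\ra,\qquad W_l=\la\mathsf g_l,(Z_{t,t'}-\Gamma_{t,t'})\mathsf f_l\ra,\\
V_{ll'}=\big\la\mathsf g_l\otimes\mathsf g_{l'},(Q^2_{t,t'}-\Gamma_{t,t'}^{\otimes2})\,\mathsf f_l\otimes\mathsf f_{l'}\big\ra .
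\end{gather*}
The same formulae hold for $\tilde Y,\tilde W,\tilde V$, with tildes on the operators of the slab $(t,t')$. By Proposition~\ref{prop:slab} and Remark~\ref{rem:slab}, the last two terms of \eqref{eq:taylor} are $O(\tau^{6/5})$, uniformly in $j$ and in large $n$.

We claim that the first two terms vanish as $n\to\infty$ for fixed $\tau$. Let
\[
\Delta_n=(Q^2_{t,t'}-\Gamma_{t,t'}^{\otimes2})-(\tilde Q^2_{t,t'}-\tilde\Gamma_{t,t'}^{\otimes2}).
\]
By Corollary~\ref{cor:strong}, $\Delta_n$ is bounded and tends to zero strongly, and hence so does $\Delta_n\otimes\Delta_n$. The families $(\mathsf f_l)$ and $(\mathsf g_l)$ are independent, so
\[
\E(V_{ll'}-\tilde V_{ll'})^2=\big\la\E(\mathsf g_l\otimes\mathsf g_{l'})^{\otimes2},\,(\Delta_n\otimes\Delta_n)\,\E(\mathsf f_l\otimes\mathsf f_{l'})^{\otimes2}\big\ra .
\]
Say $s_l\le s_{l'}$. Then $\E(\mathsf f_l\otimes\mathsf f_{l'})^{\otimes2}$ is obtained from $(f_l\otimes f_{l'})^{\otimes2}$ by applying $Q^2_{s_l,s_{l'}}$ in the first and third variables, and then $Q^4_{s_{l'},t}$. It therefore converges strongly in $L^2$. In the same way, $\E(\mathsf g_l\otimes\mathsf g_{l'})^{\otimes2}$ is bounded in $L^2$. It follows that $V-\tilde V\to0$ in $L^2(\Omega)$. The same computation shows that $V$ is bounded in $L^2(\Omega)$ and, with $\Gamma_{t,t'}-\tilde\Gamma_{t,t'}$ in place of $\Delta_n$, that $Y-\tilde Y\to0$ in $L^2(\Omega)$. This proves the claim.

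Summing \eqref{eq:taylor} over $j$, the limit superior of the absolute value in \eqref{eq:goal} is $O(\tau^{1/5})$. Since $\tau$ is arbitrary, \eqref{eq:goal} follows.

We turn to the three properties. Proposition~\ref{prop:moments} gives uniform integrability, so all moments converge. The variance of $\la g,Z_{s,t}f\ra$ is $\la g^{\otimes2},(\bar Q^2_{s,t}-\Gamma_{s,t}^{\otimes2})f^{\otimes2}\ra$. It is positive by the last claim of Proposition~\ref{prop:weak}, applied to the reversed sequence. Independence passes to the limit. For the third property, the quantity $\la g,Z_{r,t}J_mZ_{s,r}f\ra-\la g,Z_{s,t}f\ra$ is a continuous function on $\fM$. By Fatou's lemma and Corollary~\ref{cor:strong}, its second moment is at most
\[
\big\la g^{\otimes2},\bar Q^2_{r,t}\,(J_m-1)^{\otimes2}\,\bar Q^2_{s,r}f^{\otimes2}\big\ra,
\]
which tends to zero as $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
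We split the counterterm at the lag $\eps^2$, following \cite{HS23}. For a constant matrix $b$ one has $\int\Gamma_b(u,x;0,z)^2dz=\det(b^s)^{-1/2}/(8\pi u)$. We use Proposition~\ref{prop:frozen}, rescaled by $\eps$, for $u\le\eps^2$, and Proposition~\ref{prop:GS} for $u\ge\eps^2$. They give
\[
8\pi u\int\Gamma_{A_\eps}(t,x;t-u,z)^2dz=
\begin{cases}
D(t/\eps^2,x/\eps)+O\big((u/\eps^2)^{\theta/2}\big)&\text{if }u\le\eps^2,\\
\bar D+O(\eps/\sqrt u)&\text{if }u\ge\eps^2.
\end{cases}
\]
The same holds with $\Gamma_{A_\eps}(t+u,z;t,x)$ in the integrand. Let $N_{\eps,\delta}$ be the sum of the two logarithmic terms in \eqref{eq:coupling}. Inserting these estimates in \eqref{eq:vapprox} yields
\begin{equation}\label{eq:twoscale}
\sup_{\eps,\delta\in(0,1]}\Big(\|v_{A_\eps,\delta}-N_{\eps,\delta}\|_\infty+\|v^*_{A_\eps,\delta}-N_{\eps,\delta}\|_\infty\Big)<\infty .
\end{equation}
The function $v_{A_\eps,\delta}-N_{\eps,\delta}$ is periodic under $\eps^2\Z\times(\eps\Z)^2$. Let $c_{\eps,\delta}$ be its mean. With $\sigma$ as in \eqref{eq:coupling}, the function $\Xi$ is uniformly bounded, so every sequence $(\eps,\delta)\to0$ is admissible. Moreover $v-\sigma^{-2}-\vartheta$ is bounded and has mean zero on a shrinking period cell, so it tends to zero in the sense of distributions. As $A_\eps\to\bar A$ by Proposition~\ref{prop:GS}, Theorem~\ref{thm:main} applies.
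\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:existence}]
In a balanced family, the choice $\sigma^{-2}=v-\vartheta$ is positive for small $\delta$ and makes $\Xi$ uniformly bounded. So the first claim is a case of Theorem~\ref{thm:main}.

For the second, choose $\delta_n\le1/n$ such that the solution with coefficient $a_n$ and $\sigma_n^{-2}=v_{a_n,\delta_n}-\vartheta_n$ is within L\'evy--Prokhorov distance $1/n$ of $\SHF(a_n,\vartheta_n)$. The $\vartheta_n$ are uniformly bounded, so Theorem~\ref{thm:main} applies to this sequence.

For the first family, $\Gamma$ is symmetric in $(x,y)$ and depends only on $t-s$, so $v=v^*$. For the second, Proposition~\ref{prop:frozen} and \eqref{eq:vapprox} show that $v$ and $v^*$ both equal $\det(a^s)^{-1/2}|\log\delta|/(4\pi)+O(1)$. For the third, use \eqref{eq:twoscale} and the fact that $v=v^*$ for constant coefficients.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
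Since $v=v^*$, the first claim follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:AKM}.

For the second, let $\kappa_1(u;x,y)$ be the collision density for the coefficient $A$ and $\delta=1$, and put
\begin{equation}\label{eq:cA}
e(u,x)=\int\kappa_1(u;x,y)R(x-y)\,dy-\frac{\bar D\,\one_{u>1}}{8\pi u},\qquad c_A=\E\int_{[0,1]^2}\int_0^\infty e(u,x)\,du\,dx .
\end{equation}
By symmetry, $\int\Gamma_A(u,x;0,z)^2dz=\Gamma_A(2u,x;0,x)$. Let $y\in B_2(x)$. Lemma~\ref{lem:kappa} and Proposition~\ref{prop:AKM} give $|e(u,y)|\lesssim(1+u)^{-1}$ for all $u$, and $|e(u,y)|\lesssim u^{-1-(\nu\wedge\gamma)}$ for $u\ge\mathcal X(x)^2$. Hence
\[
\Theta(x):=\sup_{y\in B_2(x)}\int_0^\infty|e(u,y)|\,du\lesssim1+\log\mathcal X(x).
\]
So the stationary field $\Theta$ has all exponential moments, uniformly in $x$, and $c_A$ is well defined. By scaling,
\[
v_{A_\eps,\eps}(x)-\sigma^{-2}=\vartheta-c_A+\int_0^{\eps^{-2}}e(u,x/\eps)\,du .
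\]
Apply the ergodic theorem to $\int_0^\infty e(u,\cdot)\,du$ and to the tails $\int_U^\infty|e(u,\cdot)|\,du$ for $U\in\mathbb N$. The means of the tails tend to zero as $U\to\infty$. So, almost surely, the right-hand side converges to $\vartheta$ in the sense of distributions.

The ergodic theorem also provides deterministic constants $b_q$ such that, almost surely,
\[
\limsup_{\eps\to0}\ \sup_{|x|\le L}\int_{B_1(x)}e^{q\Theta(y/\eps)}\,dy\le b_q\qquad\text{for all }q,L\in\mathbb N .
\]
Fix a realisation with these properties and with $A_\eps\to\bar A$, and a sequence $\eps_n\to0$. Define $\hat\sigma_n=\sigma_n$ on $B_{L_n}(0)$, and $\hat\sigma_n^{-2}=v_n-\vartheta$ outside. If $L_n\to\infty$ slowly enough, the sequence $(A_{\eps_n},\eps_n,\hat\sigma_n)$ satisfies \eqref{eq:adm}. By Theorem~\ref{thm:main}, its solutions $\hat Z^n$ converge to $\SHF(\bar A,\vartheta)$.

Drive $Z^n$ and $\hat Z^n$ by the same noise. Their weights in \eqref{eq:FK} have mean one and agree on paths that stay in $B_{L_n}(0)$. For $f,g\in C_c(\R^2)$ we therefore have
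\[
\E|\la g,(Z^n_{s,t}-\hat Z^n_{s,t})f\ra|\le2\|g\|_\infty\|f\|_1\sup_{y\in\operatorname{supp}f}\mathbf P_{s,y}\Big(\sup_{s\le r\le t}|X_r|\ge L_n\Big),
\]
where $\mathbf P_{s,y}$ is the law of the diffusion started at $(s,y)$. By \eqref{eq:aronson} these laws are tight uniformly in $n$, so the right-hand side tends to zero.
\end{proof}

\appendix

\section{Step Functions}\label{app:step}

We use the notation of Step 2 in the proof of Proposition~\ref{prop:weak}. Norms are taken in $L^2(I\times\R^{2k-2})$, and $\eta=4^{-m}|I|\le1/16$.

\begin{lemma}\label{lem:step}
Uniformly over $m\ge2$ and $\chi$ in the range of $\Pi_m$,
\[
\|\cA_\alpha\chi\|_2\lesssim\|\omega_\chi\|_2\lesssim|\log\eta|\,\|\chi\|_2,\qquad\|(1-\Pi_m)\cA_\alpha\chi\|_2\lesssim\|\chi\|_2 .
\]
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:Kbound}. For the others we split the lags at $8\eta$.

\emph{Short lags.} Let $\operatorname{dist}$ be the parabolic distance. For $z'$ in a box $P'$ put
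\[
\chi^\sharp(z')=\sum_Pe^{-\operatorname{dist}(P,P')/\sqrt\eta}\,|\chi(P)|,
\]
the sum running over all boxes. Young's inequality on the grid gives $\|\chi^\sharp\|_2\lesssim\|\chi\|_2$. For $u\le8\eta$ we have $|\chi(t'+u,y)|\lesssim e^{|y-y'|/\sqrt\eta}\chi^\sharp(z')$, and the exponential is absorbed by $G_{Cu}$ at the cost of increasing $C$. The integrand in \eqref{eq:omega} vanishes if $(t'+u,y)\in P'$. With $d=\operatorname{dist}(z',\partial P')$, the short lags thus contribute at most
\[
C\chi^\sharp(z')\int_0^{8\eta}e^{-cd^2/u}\,\frac{du}u\lesssim\chi^\sharp(z')\Big(1+\log_+\frac{\sqrt\eta}d\Big)
\]
to $\omega_\chi(z')$. The square of the last factor has bounded average on each box. So the short lags contribute $O(\|\chi\|_2)$ to the norms of both $\omega_\chi$ and $\cA_\alpha\chi$.

\emph{Long lags.} The function $u^{-1}G_{Cu}(y)\one_{8\eta<u\le1}$ has integral at most $|\log\eta|$, which completes the bound on $\omega_\chi$. Now let $z',z''$ lie in the same box. By \eqref{eq:aronson} and \eqref{eq:nash},
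\[
|K^{(8\eta,1]}(z,z')-K^{(8\eta,1]}(z,z'')|\lesssim H(z-z'),
\]
where
\[
H(u,y)=\one_{7\eta\le u\le2}\,\big((\eta/u)^\gamma+\one_{u\ge1/2}\big)\,u^{-1}G_{Cu}(y).
\]
Here we used that the two lag restrictions differ only when $|u-8\eta|\le\eta$ or $|u-1|\le\eta$. Note that $\|H\|_1\lesssim1$. Since $\chi(z')=\chi(z'')$, the values at $z'$ and $z''$ of the long-lag part of $\cA_\alpha\chi$ differ by at most
\[
C\int H(z-z')\big(|\chi(z')|+|\chi(z)|\big)\,dz .
\]
Averaging over $z''$ and applying Young's inequality gives the last bound.
\end{proof}

\section{Index of Kernels}\label{app:index}

\begin{center}
\begin{tabular}{lll}
\toprule
Symbol & Meaning & Defined in\\
\midrule
$\Gamma_a$, $\Gamma_{s,t}$ & heat kernel of $\partial_t-\nabla\cdot a\nabla$ & Proposition~\ref{prop:aronson}\\
$Z_{s,t}$ & fundamental solution of \eqref{eq:she} & \eqref{eq:FK}\\
$\kappa$, $\cC$, $v$ & collision density, covariance, counterterm & \eqref{eq:v}\\
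$K_{\alpha\alpha'}$ & propagator between collision sets & Section~\ref{sec:kernels}\\
$\cI_s$, $\cO_{t,\alpha}$ & propagators into and out of a collision set & Section~\ref{sec:kernels}\\
$\cL_\alpha$ & renormalised diagonal operator & Section~\ref{sec:kernels}\\
$Q^k_{s,t}$ & $k$th moment operator & Section~\ref{sec:apriori}\\
$\cA_\alpha$ & jump part of the limit of $\cL_\alpha^*$ & Section~\ref{sec:continuity}\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
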